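\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\sK}{\mathsf K}
\newcommand{\oi}{\operatorname{i}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\gp}[2]{\langle #1,#2\rangle}

\title[Rough isometries and commensurability]{Relatively Anosov groups:\\ rough isometries and commensurability}
\author{Claude}
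\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By theorems of Schwartz and Eskin, a non-uniform lattice in a simple Lie group is determined up to commensurability by its quasi-isometry type, unless it is Fuchsian. We prove an analogue in infinite covolume. Consider two Zariski dense relatively Borel Anosov groups in higher rank whose orbits in the symmetric spaces are isometric up to a bounded additive error. No equivariance is assumed. We show that the groups are commensurable, provided that they have a cusp, or that their limit sets are disconnected or have a local cut point. This covers all free groups and surface groups. A version for vector-valued distances holds for relatively $\theta$-Anosov groups. The proof linearizes a rough isometry with respect to all Patterson-Sullivan measures at once.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

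Schwartz \cite{Sch} proved that two quasi-isometric non-uniform lattices of a rank-one simple Lie group, not locally isomorphic to $\PSL_2(\R)$, are commensurable up to an automorphism. The same holds in higher rank by the work of Eskin (\cite{Esk}, see also \cite{Dru}). Such a lattice can therefore be recovered from a metric space, with no knowledge of its group law.

For relatively Anosov groups, the higher-rank counterparts of geometrically finite Kleinian groups, quasi-isometries see much less. An orbit in the symmetric space is quasi-isometric to an orbit in the Groves-Manning cusp space \cite{CZZrel}. Kim and Oh \cite{KO} showed that each associated flow space is a reparameterization of the geodesic flow of the cusp space, with bounded multiplicative distortion of time. Up to multiplicative errors, then, the geometry depends only on the abstract relatively hyperbolic group, although these groups often come in large deformation spaces.

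In this paper we show that the situation is reversed when only additive errors are allowed: the orbit, as a metric space, determines the ambient Lie group and the commensurability class of the discrete group inside it.

Let $G$ be a connected semisimple real algebraic group with trivial center and no compact factors. Let $(X,d)$ be its symmetric space, with any $G$-invariant Riemannian metric and a basepoint $o$. Denote by $\mu:G\to\fa^+$ the Cartan projection, by $\Pi$ the set of simple roots and by $\oi$ the opposition involution. Throughout, $\theta\subset\Pi$ is $\oi$-invariant and contains a root of each simple factor. A discrete subgroup $\Ga<G$ is \emph{relatively $\theta$-Anosov} if
\begin{itemize}
\item $\alpha(\mu(x))\to\infty$ as $x\to\infty$ in $\Ga$, for each $\alpha\in\theta$;
\item distinct points of the limit set $\La\subset\F_\theta=G/P_\theta$ are in general position;
\item $\Ga$ is relatively hyperbolic, and $\La$ is equivariantly homeomorphic to its Bowditch boundary.
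\end{itemize}
It is $\theta$-Anosov if in addition there are no parabolic points. When $\theta=\Pi$ we say \emph{relatively Borel Anosov}. Objects attached to a second group $\Ga'<G'$ carry a prime. We will assume:
\begin{equation}\label{star}\tag{$*$}
\begin{gathered}
\text{$\Ga$ has a parabolic point, or $\La$ is disconnected,}\\
\text{or $\La$ has a local cut point.}
\end{gathered}
\end{equation}
This holds for every relatively Anosov group which is not Anosov. It also holds for Anosov groups which are virtually free, are virtually surface groups, or split over a finite or two-ended subgroup.

\subsection*{Rough isometries of orbits}
A map between metric spaces is a \emph{rough isometry} if it changes distances by a bounded additive amount and every point of the target is within a bounded distance of its image.

\begin{theorem}[Rigidity of orbits]\label{thm.orbit}
Suppose that $\operatorname{rank}G\ge2$. Let $\Ga<G$ and $\Ga'<G'$ be Zariski dense relatively Borel Anosov subgroups, with $\Ga$ satisfying \eqref{star}. The following are equivalent:
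\begin{enumerate}
\item the metric spaces $(\Ga o,d)$ and $(\Ga'o',d')$ are roughly isometric;
\item there is an isometry $\iota:X\to X'$ such that $\iota\Ga\iota^{-1}$ and $\Ga'$ are commensurable.
\end{enumerate}
\end{theorem}

The rank assumption is needed: the orbits of any two cocompact Fuchsian groups are roughly isometric. Their higher-rank deformations behave in the opposite way. Hitchin representations of geometrically finite Fuchsian groups are relatively Borel Anosov (\cite{Lab}, \cite{CZZcusp}), so we obtain:

\begin{corollary}
Let $\Ga,\Ga'<\PSL_n(\R)$, $n\ge3$, be Zariski dense images of Hitchin representations of two geometrically finite Fuchsian groups. If their orbits are roughly isometric, then $\Ga$ and $\Ga'$ are commensurable up to an automorphism of $\PSL_n(\R)$.
\end{corollary}

If $n\neq5$ and $n\not\equiv0,\pm1\pmod 8$, every Borel Anosov subgroup of $\PSL_n(\R)$ is virtually free or virtually a surface group (\cite{CT}, \cite{Dey}). For these groups $G$, which include $\PSL_3(\R)$ and $\PSL_4(\R)$, condition \eqref{star} is automatic.

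\subsection*{Vector-valued distances}
For a general $\theta$, the natural distance from $x$ to $y$ is $\mu_\theta(x^{-1}y)$, where $\mu_\theta$ is the projection of $\mu$ to $\fa_\theta=\bigcap_{\alpha\notin\theta}\ker\alpha$. Given a linear isomorphism $L:\fa_\theta\to\fa'_{\theta'}$, we call a map $F:\Ga\to\Ga'$ an \emph{$L$-rough isometry} if
\begin{equation}\label{eq.rough}
\sup_{x,y\in\Ga}\big\|\mu'_{\theta'}(F(x)^{-1}F(y))-L\mu_\theta(x^{-1}y)\big\|<\infty
\end{equation}
and $\Ga'=F(\Ga)\sK_0$ for some finite set $\sK_0\subset\Ga'$. Theorem \ref{thm.orbit} will be deduced from:

\begin{theorem}[Commensurability]\label{thm.main}
Suppose that $\#\theta\ge2$. Let $\Ga<G$ and $\Ga'<G'$ be Zariski dense subgroups which are relatively $\theta$-Anosov and relatively $\theta'$-Anosov respectively, with $\Ga$ satisfying \eqref{star}. If there is an $L$-rough isometry $\Ga\to\Ga'$ for some $L$, then there is an isomorphism $\pi:G\to G'$ such that $\pi(\Ga)$ and $\Ga'$ are commensurable.
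\end{theorem}

For $G=\PSL_n(\R)$ and $\theta=\{\alpha_1,\alpha_{n-1}\}$, the coordinates of $\mu_\theta(g)$ are $\log\|g\|$ and $\log\|g^{-1}\|$. So for relatively projective Anosov groups with $n\ge3$, it suffices to have $\|F(x)^{-1}F(y)\|\asymp\|x^{-1}y\|$ in place of \eqref{eq.rough}.

The proof uses the whole family of flow spaces of \cite{KO}. They are indexed by the set $\M\subset\fa_\theta^*$ of proper linear forms tangent to the growth indicator, and each has a unique measure of maximal entropy. Up to a scalar, its conditional measure on an unstable leaf with backward endpoint $\om\in\La$ is an infinite measure $\nu_\psi^\om$ on $\La-\{\om\}$, defined in \eqref{eq.leaf}. The first step turns the coarse hypothesis into an identity.

\begin{theorem}[Linearization]\label{thm.lin0}
If an $L$-rough isometry $\Ga\to\Ga'$ exists, then there are one such map, with boundary homeomorphism $f:\La\to\La'$, and a point $\om\in\La$ such that $f$ sends $\nu^\om_\psi$ to a constant multiple of ${\nu'}^{f\om}_{\psi\circ L^{-1}}$ for all $\psi\in\M$.
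\end{theorem}

We obtain such pairs $(f,\om)$ as the points of a compact minimal $\Ga$-space. The main step is to show that, on an open subset of this space, $\om$ varies while $f$ stays the same on an open part of $\La$ (Theorem \ref{thm.const}). Recurrence then forces $f$ to be locally equivariant. When there are cusps, the key point is that $f$ has a canonical derivative at each parabolic point (Proposition \ref{prop.cusp}). This comes from the amenability of the cusp groups and the strict convexity of $\M$.

\subsection*{Earlier work}
Marked length spectrum rigidity (\cite{Bur}, \cite{DK}) and the rigidity of conformal measures (\cite{KOconf}, \cite{KZ}) start from a homomorphism between the two groups. Here the homomorphism has to be produced. Once it is, we finish with the self-joining argument of \cite{DK} and \cite{KOconf}. Rough isometries between universal covers of closed manifolds were studied by Kar, Lafont and Schmidt \cite{KLS}. Zooming in on a boundary map is the method of \cite{Sch}. The idea of making a bi-Lipschitz map linear with respect to a measure comes from the work of Cooper-Pignataro \cite{CP} and Falconer-Marsh \cite{FM} on Cantor sets.

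\begin{remark}
We do not know whether \eqref{star} can be removed. The case left open is that of Anosov groups whose limit set is connected and has no local cut point. Condition \eqref{star} enters only in section \ref{sec.const}.
\end{remark}

\section{Preliminaries}

We use the notation of \cite[Section 2]{KO}. In particular, $p_\theta:\fa\to\fa_\theta$ is the canonical projection, $\lambda$ is the Jordan projection, $\mu_\theta=p_\theta\circ\mu$ and $\lambda_\theta=p_\theta\circ\lambda$. The norm on $\fa$ satisfies $d(o,go)=\|\mu(g)\|$. In terms of the $\fa_\theta$-valued Busemann map, set $\sigma(g,\xi)=\beta^\theta_\xi(g^{-1},e)$ for $g\in G$ and $\xi\in\F_\theta$. Then $\sigma(gh,\xi)=\sigma(g,h\xi)+\sigma(h,\xi)$.

\subsection*{Tits representations and the Gromov product}
For each $\alpha\in\theta$ there is an irreducible proximal representation $V_\alpha$ of $G$ whose highest weight $\chi_\alpha$ is a positive multiple of the corresponding fundamental weight (see \cite[Chapter 6]{BQ}). The forms $\chi_\alpha$ are a basis of $\fa_\theta^*$. A flag $\xi\in\F_\theta$ determines, algebraically and equivariantly, a line in $V_\alpha$ and a line in $V_\alpha^*$. Let $\xi_\alpha$ and $\xi^\alpha$ be unit vectors on these lines. For suitable Euclidean norms,
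\begin{equation}\label{eq.tits}
\chi_\alpha(\mu_\theta(g))=\log\|g\|_{V_\alpha},\qquad \chi_\alpha(\sigma(g,\xi))=\log\|g\xi_\alpha\|.
\end{equation}
We always have $\xi^\alpha(\xi_\alpha)=0$. If $\eta,\xi$ are in general position, then $\eta^\alpha(\xi_\alpha)\ne0$, and we define the Gromov product $\gp\eta\xi\in\fa_\theta$ by
$$\chi_\alpha(\gp\eta\xi)=-\log|\eta^\alpha(\xi_\alpha)|\qquad(\alpha\in\theta).$$
It satisfies
\begin{equation}\label{eq.gp}
\gp{g\eta}{g\xi}=\gp\eta\xi+\sigma(g,\xi)+\oi\sigma(g,\eta).
\end{equation}

\subsection*{Limit cone}
\begin{theorem}[Benoist \cite{Ben}]\label{thm.benoist}
Let $\Sigma$ be a Zariski dense subsemigroup of a connected semisimple real algebraic group. The smallest closed cone containing $\lambda(\Sigma)$ has non-empty interior, and is the asymptotic cone of $\mu(\Sigma)$.
\end{theorem}
This cone is called the \emph{limit cone} of $\Sigma$.

\section{Relatively Anosov groups}

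Let $\Ga<G$ be Zariski dense and relatively $\theta$-Anosov. From now on we write $\mu$ and $\lambda$ for $\mu_\theta$ and $\lambda_\theta$.

The compact metrizable space $\overline\Ga=\Ga\cup\La$ is the closure of $\Ga$ in the Gromov compactification of the Groves-Manning cusp space $(X_{GM},d_{GM})$ (\cite{GM}, \cite[Proposition 5.3]{KO}). The action of $\Ga$ on $\La$ is minimal. It has the \emph{convergence property}: if $x_n\to\xi\in\La$ and $x_n^{-1}\to\eta$, then $x_na\to\xi$ uniformly for $a$ in compact subsets of $\overline\Ga-\{\eta\}$.

For $x,y\in\Ga$ and $\xi\in\La$, put
$$\gp xy=\mu(x^{-1})+\mu(y)-\mu(x^{-1}y),\quad \gp x\xi=\mu(x^{-1})-\sigma(x^{-1},\xi),\quad \gp\xi x=\oi\gp x\xi .$$

\begin{lemma}\label{lem.gp}
\begin{enumerate}
\item The Gromov product is continuous on $\overline\Ga\times\overline\Ga$ away from the diagonal of $\La$, and its norm tends to infinity at that diagonal.
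\item If $(\xi_1,\xi_2,\xi_3)$ ranges over a compact set of triples of distinct points of $\La$, there is $c>0$ such that, for each $x\in\Ga$, we have $\|\mu(x)-\sigma(x,\xi_j)\|\le c$ for at least two values of $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $y_n\to\xi$, then $y_n/\|y_n\|$ accumulates in $\operatorname{End}(V_\alpha)$ only at operators of rank one with image $\R\xi_\alpha$. If $x_n\to\eta$, then $x_n^{-1}/\|x_n^{-1}\|$ accumulates only at operators of rank one with kernel $\ker\eta^\alpha$. By \eqref{eq.tits}, $e^{-\chi_\alpha(\gp\cdot\cdot)}$ is therefore continuous on $\overline\Ga\times\overline\Ga$, and it vanishes exactly on the diagonal of $\La$. This gives (1). For (2), note that $\mu(x)-\sigma(x,\xi_j)=\gp{x^{-1}}{\xi_j}$ and that $x^{-1}$ is close to at most one $\xi_j$.
\end{proof}

In particular, $\mu(xy_n)-\mu(y_n)\to\sigma(x,\xi)$ whenever $y_n\to\xi$.

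\subsection*{Shadows}
For $x\in\Ga$ and $R>0$, set
$$O_R(x)=\{\xi\in\La:\|\sigma(x^{-1},\xi)+\mu(x)\|<R\}=x\{\zeta\in\La:\|\gp{x^{-1}}\zeta\|<R\}.$$
By Lemma \ref{lem.gp}, our Gromov product and that of $X_{GM}$ are bounded on the same subsets of $\overline\Ga\times\overline\Ga$. So these sets are comparable to the shadows of $X_{GM}$ seen from $e$ (cf. \cite[Proposition 5.7]{KO}), and they inherit the following properties.
\begin{enumerate}
\item[(S1)] For each $R$ there is $R'$ such that $O_R(y)\subset O_{R'}(x)$ whenever $O_R(x)$ meets $O_R(y)$ and $d_{GM}(e,x)\le d_{GM}(e,y)$.
\item[(S2)] The diameter of $O_R(x)\cup\{x\}$ tends to $0$ as $x\to\infty$.
\item[(S3)] There is $R_0$ such that each conical point lies in $O_{R_0}(x)$ for infinitely many $x$. For any $R$, a parabolic point lies in $O_R(x)$ for only finitely many $x$.
\end{enumerate}
Every point of $\La$ is conical or parabolic, and there are countably many parabolic points.

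\subsection*{Parabolic points}
Let $p$ be a parabolic point and $P$ its stabilizer in $\Ga$. The group $P$ is infinite, finitely generated and virtually nilpotent (\cite{ZZ}, \cite[Section 4]{CZZrel}). It acts properly and cocompactly on $\La-\{p\}$, and $u\to p$ as $u\to\infty$ in $P$. Since $\|\mu(x)\|\ll d_{GM}(e,x)+1$ \cite[Theorem 5.6]{KO}, the construction of the cusp space gives
\begin{equation}\label{eq.log}
\|\mu(u)\|\ll\log(2+|u|)\qquad(u\in P),
\end{equation}
where $|u|$ is a word length on $P$. The map $u\mapsto\sigma(u,p)$ is a homomorphism of size $O(\|\mu(u)\|)$. Hence
\begin{equation}\label{eq.zero}
\sigma(u,p)=0\qquad(u\in P).
\end{equation}

\begin{lemma}\label{lem.height}
There is $c>0$ such that each $x\in\Ga$ can be written as $x=uy$ with $u\in P$ and $\|\sigma(x^{-1},p)-\mu(y^{-1})\|\le c$.
\end{lemma}

\begin{proof}
Fix a compact set $Q$ with $PQ=\La-\{p\}$, and two distinct points of $\La$. Given $x$, let $\zeta$ be one of the two points that is farthest from $x^{-1}p$, and choose $y\in Px$ with $y\zeta\in Q$. By \eqref{eq.zero}, $\sigma(x^{-1},p)=\mu(y^{-1})-\gp yp$. So it suffices to show that these elements $y$ stay away from $p$.

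Suppose that $y_n\to p$, with the same $\zeta$ for all $n$. As $\zeta\in y_n^{-1}Q$, the convergence property gives $y_n^{-1}\to\zeta$. But $y_n^{-1}p=x_n^{-1}p$ stays away from $\zeta$. Thus $p\in O_R(y_n)$ for some $R$ and all $n$, contrary to (S3).
\end{proof}

\subsection*{Patterson-Sullivan measures}
A form $\psi\in\fa_\theta^*$ is \emph{proper} if $\psi(\mu(x))\to+\infty$ as $x\to\infty$ in $\Ga$. Its critical exponent $\delta_\psi$ is then positive and finite \cite{CZZrel}. The set $\M$ consists of the proper forms with $\delta_\psi=1$. Each $\chi_\alpha$ is proper, so $\M$ spans $\fa_\theta^*$.

For $\psi\in\M$, there is a unique probability measure $\nu_\psi$ on $\La$ with
$$\nu_\psi(xE)=\int_Ee^{-\psi(\sigma(x,\xi))}\,d\nu_\psi(\xi)\qquad(x\in\Ga),$$
and it has no atoms (\cite{CZZrel}, see \cite[Section 9]{KO}). It has full support by minimality. For large $R$, the complement of $x^{-1}O_R(x)$ has uniformly small diameter. This gives the shadow lemma
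\begin{equation}\label{eq.shadow}
\nu_\psi(O_R(x))\asymp_R e^{-\psi(\mu(x))}.
\end{equation}
For $\om\in\La$, define a measure on $\La-\{\om\}$ by
\begin{equation}\label{eq.leaf}
d\nu^\om_\psi(\xi)=e^{\psi(\gp\om\xi)}\,d\nu_\psi(\xi).
\end{equation}
By \eqref{eq.gp},
\begin{equation}\label{eq.scale}
\nu_\psi^{x\om}(xE)=e^{\psi(\oi\sigma(x,\om))}\,\nu_\psi^\om(E).
\end{equation}

\begin{lemma}\label{lem.curved}
Suppose that $\#\theta\ge2$. If $t\in\R$ and $w\in\fa_\theta$ satisfy $\psi(w)=t$ for all $\psi\in\M$, then $t=0$ and $w=0$.
\end{lemma}

\begin{proof}
Take $\psi_1\ne\psi_2$ in $\M$ and let $\bar\psi$ be their average. The Poincar\'e series of $\bar\psi$ diverges at its critical exponent \cite{CZZrel}. In this situation, \cite[Theorem 13.1]{CZZtr} says that $\delta_{\bar\psi}<1$ unless $\psi_1=\psi_2$ on $\lambda(\Ga)$, and the latter is excluded by Theorem \ref{thm.benoist}. Since $\delta_{\bar\psi}\bar\psi\in\M$, we get $t=\delta_{\bar\psi}t$. So $t=0$, and then $w=0$.
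\end{proof}

\begin{lemma}\label{lem.nondeg}
Let $\alpha\in\theta$ and $a,b\in\La$. Suppose that $\eta\mapsto\chi_\alpha(\gp\eta a-\gp\eta b)$ is constant on a set $E\subset\La-\{a,b\}$ whose closure has non-empty interior in $\La$. Then $a=b$.
\end{lemma}

\begin{proof}
If $a\ne b$, then $a_\alpha$ and $b_\alpha$ are independent, since $a^\alpha(a_\alpha)=0\ne a^\alpha(b_\alpha)$. By hypothesis there is $c>0$ such that each $\eta^\alpha$, $\eta\in\overline E$, vanishes on one of the vectors $a_\alpha\pm cb_\alpha$. Finitely many translates of $\overline E$ cover $\La$. So a $\Ga$-orbit in $\mathbb P(V_\alpha^*)$ lies in a finite union of hyperplanes. As $\Ga$ is Zariski dense and $G$ is connected, a $G$-orbit lies in one hyperplane. This contradicts irreducibility.
\end{proof}

\section{Rough isometries and boundary maps}

For the rest of the paper, $\Ga$ and $\Ga'$ are Zariski dense, and relatively $\theta$-Anosov and relatively $\theta'$-Anosov respectively.

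Suppose that an $L$-rough isometry exists. We identify $\fa'_{\theta'}$ with $\fa_\theta$ by $L$, and use the same norm on both. Let $\cR$ be the set of $L$-rough isometries with $F(e)=e$, with a fixed bound $C$ in \eqref{eq.rough} and a fixed set $\sK_0$, chosen so that $\cR\ne\emptyset$. Since $\mu$ and $\mu'$ are proper, $\cR$ is compact and metrizable for pointwise convergence. The group $\Ga$ acts on it continuously on the right by
$$(F\cdot x)(y)=F(x)^{-1}F(xy).$$
Note that for fixed $y$, this expression takes finitely many values. The fibers of $F\in\cR$ have bounded size, so the two groups have the same proper forms and the same critical exponents. Thus $\M'=\M$.

\begin{lemma}\label{lem.bdry}
Each $F\in\cR$ extends continuously to $\overline\Ga$, by a homeomorphism $f:\La\to\La'$ which depends continuously on $F$ in the uniform topology. We have
\begin{equation}\label{eq.bdry}
\|\gp{f\eta}{f\xi}-\gp\eta\xi\|\le3C,\qquad\|\sigma'(F(x)^{-1},f\xi)-\sigma(x^{-1},\xi)\|\le2C.
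\end{equation}
Moreover, $f$ maps the parabolic points of $\Ga$ onto those of $\Ga'$.
\end{lemma}

\begin{proof}
By definition, $\|\gp{F(x)}{F(y)}-\gp xy\|\le3C$ on $\Ga\times\Ga$. Let $F_n\to F$ in $\cR$, and let $x_n$ and $y_m$ converge to $\xi\in\La$. Suppose that $F_n(x_n)\to\xi'$ and $F(y_m)\to\eta'$; both limits are in $\La'$. Choose $n(m)\ge m$ with $F_{n(m)}(y_m)=F(y_m)$. Since $\|\gp{y_m}{x_{n(m)}}\|\to\infty$, Lemma \ref{lem.gp} gives $\xi'=\eta'$. So the evaluation map extends continuously to $\cR\times\overline\Ga$.

The inequalities \eqref{eq.bdry} follow by taking limits, and the first shows that $f$ is injective. It is surjective because $\Ga'=F(\Ga)\sK_0$. The second inequality gives
\begin{equation}\label{eq.fshadow}
O'_{R-3C}(F(x))\subset f(O_R(x))\subset O'_{R+3C}(F(x)).
\end{equation}
Together with (S3) and $\Ga'=F(\Ga)\sK_0$, this proves the last claim.
\end{proof}

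The boundary map of $F\cdot x$ is $F(x)^{-1}\circ f\circ x$.

\subsection*{The Riemannian distance}
In the Borel case, the real-valued distance already determines the vector-valued one. The next proposition is independent of the discussion above.

\begin{proposition}\label{prop.riem}
Let $\theta=\Pi$ and $\theta'=\Pi'$. If $\Ga o$ and $\Ga'o'$ are roughly isometric, then there is an $L$-rough isometry $\Ga\to\Ga'$ for some linear isometry $L:\fa\to\fa'$.
\end{proposition}

\begin{proof}
There is $F:\Ga\to\Ga'$ with $F(e)=e$, $\Ga'=F(\Ga)\sK_0$ and
$$\big|\,\|\mu'(F(x)^{-1}F(y))\|-\|\mu(x^{-1}y)\|\,\big|\le C .$$
All such maps form a compact $\Ga$-invariant set $\cR_0$.

\smallskip\noindent{\bf Step 1: horofunctions.}
For $\xi\in\La$ and a unit vector $w\in\fa^+$, let $b_{\xi,w}(x)=(w,\sigma(x^{-1},\xi))$, where $(\cdot,\cdot)$ is the inner product of $\fa$. The quantity $(w,\mu(x))$ is non-negative and tends to infinity with $x$. So by Lemmas \ref{lem.gp} and \ref{lem.height}:
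\begin{enumerate}
\item[(i)] if $b_{\xi,w}(x_n)\to-\infty$, then $x_n\to\xi$ and $\xi$ is conical;
\item[(ii)] if $\xi\in O_R(x_n)$ and $x_n\to\infty$, then $b_{\xi,w}(x_n)\to-\infty$ for all $w$.
\end{enumerate}
Let $w$ be a unit vector of the limit cone. The set of $\xi$ for which there is a sequence $y_n\to\xi$ with $\mu(y_n)/\|\mu(y_n)\|\to w$ is non-empty, closed and invariant, hence equal to $\La$. For such a sequence, $\|\mu(x^{-1}y_n)\|-\|\mu(y_n)\|\to b_{\xi,w}(x)$. Passing to a subsequence of $F(y_n)$, we find $\xi'$ and $w'$ with
\begin{equation}\label{eq.horo}
|b_{\xi,w}-b'_{\xi',w'}\circ F|\le2C\quad\text{on }\Ga.
\end{equation}

Let $\xi$ be conical and take $x_n$ as in (ii). By (i) for $\Ga'$, any $\xi'$ satisfying \eqref{eq.horo} is conical and equals $\lim F(x_n)$. It is thus independent of $w$, and we call it $f\xi$. The map $f$ is injective. Indeed, if $f\xi\in O'_R(F(x_n))$ and $x_n\to\infty$, then (ii), \eqref{eq.horo} and (i) give $x_n\to\xi$. Since \eqref{eq.horo} passes to limits, $f\xi$ depends continuously on $F\in\cR_0$. The map attached to $F\cdot y$ is $F(y)^{-1}\circ f\circ y$.

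\smallskip\noindent{\bf Step 2: the linear map.}
Let $w$ run through a fixed basis of $\fa$ in the limit cone. Then \eqref{eq.horo} gives, for each conical $\xi$, a linear map $M_\xi:\fa'\to\fa$ with
\begin{equation}\label{eq.M}
\|\sigma(x^{-1},\xi)-M_\xi\,\sigma'(F(x)^{-1},f\xi)\|\le C_1\qquad(x\in\Ga),
\end{equation}
where $C_1$ is independent of $\xi$. Suppose that $x_n\to\zeta\in\La$, that $F(x_n)\to\zeta'$, and that the directions of $\mu(x_n^{-1})$ and $\mu'(F(x_n)^{-1})$ converge to unit vectors $u$ and $u'$. If $\xi\ne\zeta$ and $f\xi\ne\zeta'$, then \eqref{eq.M} and Lemma \ref{lem.gp} give $M_\xi u'=u$. By Theorem \ref{thm.benoist}, finitely many such $u'$ span $\fa'$. So $M_\xi$ equals a fixed map $M$ for all $\xi$ outside a finite set $E$.

Choose distinct conical points $\xi_1,\xi_2,\xi_3$ outside $\Ga E$. Apply \eqref{eq.M} at the point $y\xi_j$ to $x$ and to $y$, and subtract:
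$$\|\sigma(x^{-1}y,\xi_j)-M\sigma'(F(x)^{-1}F(y),\xi_j')\|\le2C_1,\qquad\xi_j'=F(y)^{-1}f(y\xi_j).$$
By Step 1 and the compactness of $\cR_0$, the triple $(\xi_j')$ stays in a compact set of distinct triples. Lemma \ref{lem.gp}(2) provides an index $j$ which is good for both groups. Hence $\mu(x^{-1}y)-M\mu'(F(x)^{-1}F(y))$ is bounded. It follows that $M$ maps the limit cone of $\Ga'$ onto that of $\Ga$ and preserves the norm there. Both cones have interior, so $M$ is an isometry onto $\fa$. Take $L=M^{-1}$.
\end{proof}

\section{Linearization}

Assume that $\cR\ne\emptyset$. Let $\Ga$ act on the compact space $\cR\times\La$ by
$$(F,\om)\cdot x=(F\cdot x,x^{-1}\om),$$
and fix a minimal non-empty closed invariant subset $Z$. For $z=(F_z,\om_z)\in Z$, let $f_z$ be the boundary map of $F_z$ and $\om_z'=f_z\om_z$. For a measure $\nu'$ on $\La'$, we write $f^*\nu'(E)=\nu'(fE)$. This section is devoted to the following form of Theorem \ref{thm.lin0}.

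\begin{theorem}\label{thm.lin}
There are constants $c_\psi>0$ and a continuous map $Z\to\fa_\theta$, $z\mapsto v_z$, such that
$$f_z^*{\nu'}_\psi^{\om_z'}=c_\psi\,e^{\psi(v_z)}\,\nu_\psi^{\om_z}\qquad\text{for all $z\in Z$ and $\psi\in\M$.}$$
\end{theorem}

\begin{lemma}\label{lem.vitali}
Let $\psi\in\M$.
\begin{enumerate}
\item We have $f^*\nu'_\psi\asymp\nu_\psi$, uniformly in $F\in\cR$.
\item If $h\in L^1(\nu_\psi)$, then for $\nu_\psi$-a.e.\ $\xi$ and every large integer $R$, the average of $|h-h(\xi)|$ over $O_R(x)$ tends to $0$ as $x\to\infty$ with $\xi\in O_R(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a family of shadows $O_R(x)$, select disjoint ones greedily in order of increasing $d_{GM}(e,x)$. By (S1), their $R'$-enlargements cover the union of the family.

By \eqref{eq.fshadow}, both $\nu_\psi$ and $f^*\nu'_\psi$ satisfy \eqref{eq.shadow} with uniform constants. Both are atomless, hence carried by the conical points. Call them $\nu_1,\nu_2$, in either order. For large $R$, the conical points of an open set $U$ are covered by shadows $O_R(x)\subset U$. Summing over the selected ones,
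$$\nu_1(U)\le\sum\nu_1(O_{R'}(x))\ll\sum\nu_2(O_R(x))\le\nu_2(U).$$
This proves (1). The same selection gives the weak $(1,1)$ inequality for the maximal function over the shadows $O_R(x)$. Statement (2) holds for continuous $h$ by (S2), and follows in general by density.
\end{proof}

\subsection*{Proof of Theorem \ref{thm.lin}}
Fix $\psi$, and let $h_z$ be the density of $f_z^*{\nu'}_\psi^{\om_z'}$ with respect to $\nu_\psi^{\om_z}$. By Lemma \ref{lem.vitali}(1) and \eqref{eq.bdry}, $\log h_z$ is uniformly bounded. By \eqref{eq.scale},
\begin{equation}\label{eq.h}
h_{z\cdot x}=e^{\psi(\kappa(z,x))}\,h_z\circ x,\qquad\kappa(z,x)=\oi'\sigma'(F_z(x)^{-1},\om_z')-\oi\sigma(x^{-1},\om_z).
\end{equation}
If $z_n\to z$, then both measures converge vaguely on $\La-\{\om_z\}$, by Lemma \ref{lem.bdry}. So the set $Z_\psi$ of $z\in Z$ for which $h_z$ is constant is closed and invariant.

We show that $Z_\psi\ne\emptyset$. Take any $z\in Z$ and a conical point $\xi\ne\om_z$ at which Lemma \ref{lem.vitali}(2) holds for $h_z$. Take $x_n\to\xi$ with $\xi\in O_{R_0}(x_n)$ such that $z\cdot x_n$ converges, say to $\bar z$. The convergence property gives $\lim x_n^{-1}=\lim x_n^{-1}\om_z=\om_{\bar z}$. Let $Q\subset\La-\{\om_{\bar z}\}$ be compact. Then $x_nQ\subset O_R(x_n)$ for some large integer $R$ and all large $n$. Hence
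$$\int_Q|h_z\circ x_n-h_z(\xi)|\,d\nu_\psi\ll\frac1{\nu_\psi(O_R(x_n))}\int_{O_R(x_n)}|h_z-h_z(\xi)|\,d\nu_\psi\longrightarrow0 .$$
The numbers $\psi(\kappa(z,x_n))$ are bounded, and we may assume that they converge. By \eqref{eq.h}, $h_{\bar z}$ is constant.

By minimality, $Z_\psi=Z$ for every $\psi\in\M$. Denote the constant by $h_\psi(z)$; it is continuous in $z$. Fix $z_0\in Z$ and put $c_\psi=h_\psi(z_0)$. Define $v_z$ by requiring $h_\psi(z)=c_\psi e^{\psi(v_z)}$ for $\psi$ in a basis of $\fa_\theta^*$ contained in $\M$. By \eqref{eq.h}, $v_{z_0\cdot x}=\kappa(z_0,x)$, and the identity holds for all $\psi\in\M$ on the orbit of $z_0$. This orbit is dense, which completes the proof.\qed

\medskip
We can rewrite Theorem \ref{thm.lin} as
\begin{equation}\label{eq.D}
f_z^*\nu'_\psi=c_\psi\,e^{\psi(D_z)}\,\nu_\psi,\qquad D_z(\xi)=v_z+\gp{\om_z}\xi-\gp{\om_z'}{f_z\xi}.
\end{equation}
The \emph{derivative} $D_z(\xi)\in\fa_\theta$ is bounded and jointly continuous on $\{\xi\ne\om_z\}$.

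\section{Derivatives at parabolic points}

The goal of this section is to show that the derivative at a parabolic point depends only on that point and its image.

\begin{proposition}\label{prop.cusp}
Suppose that $\#\theta\ge2$, and let $p\in\La$ be parabolic. If $z,\tilde z\in Z$ satisfy $\om_z,\om_{\tilde z}\ne p$ and $f_zp=f_{\tilde z}p$, then $D_z(p)=D_{\tilde z}(p)$.
\end{proposition}

\begin{proof}
Let $p'=f_zp$, and let $P,P'$ be the stabilizers of $p,p'$. Fix a continuous function $\varphi\ge0$ with compact support $Q\subset\La-\{p\}$ such that $\sum_{u\in P}\varphi\circ u^{-1}=1$ on $\La-\{p\}$. For $S\subset P$, put $\varphi_S=\sum_{u\in S}\varphi\circ u^{-1}$. Choose $\varphi'$ and $Q'$ in the same way for $P'$.

Let $u\to\infty$ in $P$, so that $u^{-1}\to p$. For fixed $s\in P$, we have
\begin{equation}\label{eq.slow}
\mu(us)-\mu(u)=\oi\big(\mu(s^{-1}u^{-1})-\mu(u^{-1})\big)\longrightarrow\oi\sigma(s^{-1},p)=0 .
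\end{equation}
Also $\sigma(u,\zeta)=\mu(u)-\gp p\zeta+o(1)$ uniformly on $Q$, and therefore
\begin{equation}\label{eq.tile}
\int\varphi\circ u^{-1}\,d\nu_\psi=(m_\psi+o(1))\,e^{-\psi(\mu(u))},\qquad m_\psi=\int\varphi\,d\nu_\psi^p>0 .
\end{equation}
The same holds for $P'$, with constants $m'_\psi$.

\smallskip\noindent{\bf Step 1: matching the two tilings.}
Write $F=F_z$ and $f=f_z$. By \eqref{eq.zero} and \eqref{eq.bdry}, $\sigma'(F(u)^{-1},p')$ is bounded for $u\in P$. So Lemma \ref{lem.height} gives $T(u)\in P'$ such that $T(u)^{-1}F(u)$ takes finitely many values. By Lemma \ref{lem.bdry}, the maps $f_u=T(u)^{-1}\circ f\circ u$ lie in a compact set of homeomorphisms sending $p$ to $p'$. Hence they send any compact subset of $\La-\{p\}$ into a common compact subset of $\La'-\{p'\}$, and similarly for their inverses.

Write $u\sim u'$ if $f(uQ)$ meets $u'Q'$. Every $u'\in P'$ is related to some $u\in P$. Since $P$ and $P'$ act properly, there are a finite set $\sK'\subset P'$ and a finite symmetric set $\sK\subset P$ such that
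\begin{equation}\label{eq.sim}
u\sim u'\ \Rightarrow\ u'\in T(u)\sK',\qquad\quad u\sim u'\text{ and }u_1\sim u'\ \Rightarrow\ u_1\in u\sK .
\end{equation}
Indeed, in the first case $T(u)^{-1}u'Q'$ meets $f_uQ$, and in the second $u^{-1}u_1Q$ meets $f_u^{-1}(\sK'Q')$.

\smallskip\noindent{\bf Step 2: averaging over a F\o lner set.}
Let $\e>0$. As $P$ is amenable, there is a non-empty finite $B\subset P$ with $\#(B\sK)\le e^\e\#B$. Put
$$N(u)=\{u'\in P':ub\sim u'\text{ for some }b\in B\}.$$
The sets $T(u)^{-1}N(u)$ lie in a finite set independent of $u$. We have
$$\varphi_{uB}\le\varphi'_{N(u)}\circ f\le\varphi_{uB\sK},$$
because wherever one of these functions is positive, the next one equals $1$. Integrate against $f^*\nu'_\psi$. The supports converge to $p$ as $u\to\infty$, so \eqref{eq.D}, \eqref{eq.slow} and \eqref{eq.tile} give, for each $\psi\in\M$,
\begin{equation}\label{eq.folner}
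\limsup_{u\to\infty}\left|\log\frac{\#N(u)}{\#B}-\psi(w(u))-\log\frac{c_\psi m_\psi}{m'_\psi}\right|\le\e,
\end{equation}
where $w(u)=D_z(p)+\mu'(T(u))-\mu(u)$.

By Lemma \ref{lem.curved}, there are $\psi_0,\dots,\psi_r\in\M$ such that $(t,w)\mapsto(t-\psi_j(w))_j$ is an isomorphism $\R\times\fa_\theta\to\R^{r+1}$. Let $(t_0,w_0)$ be the preimage of $\big(\log(c_{\psi_j}m_{\psi_j}/m'_{\psi_j})\big)_j$. It depends on $p$ and $p'$, but not on $z$. Since $w(u)$ does not depend on $\e$, we deduce from \eqref{eq.folner} that
\begin{equation}\label{eq.limit}
w(u)\to w_0,\qquad\limsup_{u\to\infty}\left|\log\frac{\#N(u)}{\#B}-t_0\right|\le C_1\e,
\end{equation}
with $C_1$ independent of $\e$.

\smallskip\noindent{\bf Step 3: counting.}
Fix $\psi\in\M$ and put $s_z=\psi(w_0-D_z(p))$. Let $n(t)$ be the number of $u\in P$ with $\psi(\mu(u))\le t$, and define $n'(t)$ in the same way for $P'$. We count the pairs $(u,u')$ with $u'\in N(u)$. By \eqref{eq.slow} and \eqref{eq.limit}, all but finitely many of them satisfy
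$$|\psi(\mu'(u'))-\psi(\mu(u))-s_z|\le\e .$$
A given $u'$ is paired exactly with the elements $u_1b^{-1}$, where $u_1\sim u'$ and $b\in B$. By \eqref{eq.sim}, their number is between $\#B$ and $\#(\sK B^{-1})\le e^\e\#B$. The number of $u'$ paired with a given $u$ is estimated in \eqref{eq.limit}. Hence, for all large $t$,
$$e^{-C_2\e}\,n'(t+s_z-\e)\le e^{t_0}\,n(t)\le e^{C_2\e}\,n'(t+s_z+\e),$$
with $C_2$ independent of $\e$. The same inequalities hold for $\tilde z$, with the same $t_0$ and $w_0$.

Suppose that $|s_z-s_{\tilde z}|=3\tau>0$. For every $\e<\tau$, we get $n'(t+\tau)\le e^{2C_2\e}n'(t)$ for all large $t$. So $n'$ grows subexponentially. But $P'$ is infinite, so $n'$ grows at least exponentially by \eqref{eq.log}. Therefore $\psi(D_z(p))=\psi(D_{\tilde z}(p))$. As $\M$ spans $\fa_\theta^*$, the proposition follows.
\end{proof}

\section{Local constancy of boundary maps}\label{sec.const}

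\begin{theorem}\label{thm.const}
Suppose that $\#\theta\ge2$ and that $\Ga$ satisfies \eqref{star}. There are non-empty open sets $Z_0\subset Z$ and $W\subset\La$ such that $f_z|_W$ is the same for all $z\in Z_0$, and the closure of $\{\om_z:z\in Z_0\}$ is disjoint from $\overline W$.
\end{theorem}

Fix $z_1\in Z$ and a non-empty open set $W\subset\La$ with $\om_{z_1}\notin\overline W$. We will find $Z_0$ inside any small neighborhood of $z_1$, so the last condition will hold.

Condition \eqref{star} puts us in at least one of the following cases:
\begin{enumerate}
\item[(A)] $\Ga$ has a parabolic point;
\item[(B)] there is a countable family $\cU$ of non-empty open subsets of $\La$, invariant under all homeomorphisms of $\La$, with a member which is not dense;
\item[(C)] $\Ga$ has no parabolic point and $\La$ is a circle.
\end{enumerate}
Indeed, if (A) fails, then $\Ga$ is hyperbolic with boundary $\La$. If $\La$ is disconnected, let $\cU$ be the family of non-empty clopen sets. Suppose that $\La$ is connected, has a local cut point and is not a circle. Then $\La$ is locally connected \cite{Swa}, and Bowditch \cite{Bow} constructs from the topology of $\La$ alone a non-trivial splitting of $\Ga$ over two-ended subgroups. The limit sets of the edge stabilizers form a countable set of separating pairs, invariant under all homeomorphisms of $\La$. Let $\cU$ consist of the components of the complements of these pairs.

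\subsection*{Proof of Theorem \ref{thm.const} in cases (A) and (B)}
Fix $\alpha\in\theta'$, and let $\psi\in\M$ be a positive multiple of $\chi'_\alpha$. Choose an open neighborhood $Z_1$ of $z_1$ and a compact set $W'\subset\La'-\{\om'_{z_1}\}$ containing $f_z(\overline W)$ for all $z\in Z_1$. Put
$$q_z=(\om_z,\om_z',v_z)\in\F_\theta\times\F'_{\theta'}\times\fa_\theta,$$
and take real analytic coordinates centered at $q_{z_1}$. The functions $\eta\mapsto\gp\eta\xi$ for $\xi\in\overline W$, and $\eta'\mapsto\gp{\eta'}{\xi'}$ for $\xi'\in W'$, extend to uniformly bounded holomorphic functions on a common complex polydisc. Let $\mathbb B$ be a smaller closed polydisc centered at $q_{z_1}$. Shrinking $Z_1$, we assume that $q_z\in\mathbb B$ and $\om'_z\notin W'$ for all $z\in Z_1$.

\smallskip\noindent{\bf Step 1: countably many equations.}
To each $z\in Z_1$ we attach a family $\cE_z$ of holomorphic functions of $(\eta,\eta',v)$. In case (A), it consists of the functions
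$$\psi\big(v+\gp\eta p-\gp{\eta'}{f_zp}-D_z(p)\big),\qquad p\in W\text{ parabolic}.$$
In case (B), it consists of the functions
$$\int_{f_zU}e^{\psi(\gp{\eta'}{\xi'})}\,d\nu'_\psi(\xi')-c_\psi e^{\psi(v)}\int_Ue^{\psi(\gp\eta\xi)}\,d\nu_\psi(\xi),\qquad U\in\cU,\ U\subset W.$$
All members of $\cE_z$ vanish at $q_z$, by \eqref{eq.D} and Theorem \ref{thm.lin}. The union $\cE=\bigcup_{z\in Z_1}\cE_z$ is countable. In case (A), this follows from Proposition \ref{prop.cusp}, since $f_zp$ is parabolic. In case (B), it holds because the family $f_z\cU$ does not depend on $z$.

Let $Y_z$ be the common zero set of $\cE_z$ in $\mathbb B$. On a compact set, any intersection of complex analytic subsets of a domain coincides with a finite subintersection \cite[\S5.7]{Chi}. So $Y_z$ is cut out by a finite subset of $\cE$, and only countably many sets $Y_z$ occur. By Baire's theorem, there are a non-empty open set $Z_0\subset Z_1$ and a dense subset $Z_*\subset Z_0$ on which $Y_z$ is constant. Consequently,
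\begin{equation}\label{eq.share}
\text{all members of $\cE_z$ vanish at $q_y$, for all $z,y\in Z_*$.}
\end{equation}

\smallskip\noindent{\bf Step 2: the points $\om'_y$ are somewhere dense.}
Let $E=\{\om'_y:y\in Z_*\}$ and fix $z\in Z$. By minimality and compactness, there is a finite set $\sK_1\subset\Ga$ such that, for each $x\in\Ga$, we have $z\cdot xs\in Z_0$ for some $s\in\sK_1$. For such $s$, we have $F_z(xs)^{-1}\om_z'\in\overline E$. Every element of $\Ga'$ has the form $F_z(xs)k$, with $x,s$ as above and $k$ in a fixed finite set. So finitely many translates of $\overline E$ cover $\Ga'\om_z'$, and hence $\La'$. Thus $\overline E$ has non-empty interior.

\smallskip\noindent{\bf Step 3: conclusion.}
Let $z,\tilde z\in Z_*$. In case (A), \eqref{eq.share} shows that $\psi(\gp{\eta'}{f_zp}-\gp{\eta'}{f_{\tilde z}p})$ is independent of $\eta'\in E$. By Lemma \ref{lem.nondeg}, $f_zp=f_{\tilde z}p$ for all parabolic $p\in W$, and these points are dense in $W$.

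In case (B), let $\xi\in W$ and take a non-dense $U\in\cU$. By minimality, there are $x_n\to\xi$ with $\lim x_n^{-1}\notin\overline U$. The sets $U_n=x_nU\in\cU$ then shrink to $\xi$. By \eqref{eq.share}, ${\nu'}_\psi^{\eta'}(f_zU_n)={\nu'}_\psi^{\eta'}(f_{\tilde z}U_n)$ for $\eta'\in E$ and large $n$. Hence
$$\psi\big(\gp{\eta'}{f_z\xi}-\gp{\eta'}{f_{\tilde z}\xi}\big)=\lim_{n\to\infty}\log\frac{\nu'_\psi(f_{\tilde z}U_n)}{\nu'_\psi(f_zU_n)} .$$
The right side is independent of $\eta'\in E$, so $f_z\xi=f_{\tilde z}\xi$ by Lemma \ref{lem.nondeg}.

In both cases $f_z|_W$ is constant on $Z_*$, and by continuity on $Z_0$.\qed

\subsection*{Proof of Theorem \ref{thm.const} in case (C)}
We claim that $f_z|_W=f_{z_1}|_W$ for all $z$ near $z_1$. Otherwise there are $z_n\to z_1$ and $\xi_n\in W$ such that $g_n=f_{z_1}^{-1}\circ f_{z_n}$ moves $\xi_n$. The homeomorphisms $g_n$ converge uniformly to the identity, so they preserve the orientation for large $n$. By \eqref{eq.D},
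$$g_n^*\nu_\psi=e^{\psi(\e_n)}\nu_\psi,\qquad\e_n=D_{z_n}-D_{z_1}\circ g_n,$$
and $\e_n\to0$ uniformly on a neighborhood of $\overline W$.

Let $I_n$ be the short arc from $\xi_n$ to $g_n\xi_n$. Choose $N_n\to\infty$ so slowly that $N_n\sup\|\e_n\|\to0$ on this neighborhood and $N_n\operatorname{dist}(g_n,\operatorname{id})\to0$. The arcs $g_n^kI_n$, $0\le k<N_n$, are consecutive, and their union is an arc $J_n$ whose diameter tends to $0$. For each $\psi\in\M$, these $N_n$ arcs have the same $\nu_\psi$-measure up to a factor $1+o(1)$. The same is then true for $\nu_\psi^\om$, where $\om=\om_{z_1}$.

The group $\Ga$ acts cocompactly on triples of distinct points. After passing to a subsequence, there are therefore $x_n\in\Ga$ such that $x_nJ_n$ converges to a non-degenerate closed arc $J$ and $x_n\om\to\eta\notin J$. By \eqref{eq.scale}, the arcs $x_ng_n^kI_n$ divide $x_nJ_n$ into $N_n$ pieces of asymptotically equal $\nu_\psi^{x_n\om}$-measure, for every $\psi$. In the limit, the normalized restriction of $\nu_\psi^\eta$ to $J$ does not depend on $\psi$. In particular, $\nu_{\psi_1}\asymp\nu_{\psi_2}$ on $J$ for any $\psi_1,\psi_2\in\M$.

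Every element of infinite order has a conjugate $\gamma$ whose attracting point is in the interior of $J$. For a small arc $U$ around that point,
$$\nu_\psi(\gamma^nU)\asymp e^{-\psi(\mu(\gamma^n))}=e^{-n\psi(\lambda(\gamma))+o(n)} .$$
So $\psi_1=\psi_2$ on $\lambda(\Ga)$, and $\psi_1=\psi_2$ by Theorem \ref{thm.benoist}. This is impossible for all pairs, since $\M$ spans a space of dimension $\#\theta\ge2$.\qed

\section{Commensurability}

Assume the hypotheses of Theorem \ref{thm.main}, and let $Z_0$ and $W$ be given by Theorem \ref{thm.const}. Fix $z\in Z_0$ and write $F=F_z$ and $f=f_z$. The set
$$\Sigma=\{(x,x')\in\Ga\times\Ga':xW\subset W\text{ and }f\circ x=x'\circ f\text{ on }W\}$$
is a semigroup. Let $\Delta<\Ga\times\Ga'$ be the group it generates.

\begin{lemma}\label{lem.index}
The projections of $\Delta$ have finite index in $\Ga$ and in $\Ga'$.
\end{lemma}

\begin{proof}
If $z\cdot x\in Z_0$, then $F(x)^{-1}\circ f\circ x=f$ on $W$. Fix $\xi_0\in W$, and suppose that $x_n\to\xi_0$, $x_n^{-1}\to\eta$ and $z\cdot x_n\in Z_0$. Since $\om_z\ne\xi_0$, we have $\eta=\lim x_n^{-1}\om_z=\lim\om_{z\cdot x_n}\notin\overline W$. So $x_nW\subset W$ for large $n$. Hence the set
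$$S=\{x\in\Ga:(x,F(x))\in\Sigma\}$$
contains every $x$ close enough to $\xi_0$ for which $z\cdot x\in Z_0$.

By minimality, there is a finite set $\sK_1$ such that $z\cdot x\sK_1$ meets $Z_0$ for each $x\in\Ga$. So every $x\in\Ga$ close to $\xi_0$ lies in $S\sK_1^{-1}$. An element of $\Ga'$ close to $f\xi_0$ lies in $F(x)\sK_0$ for such an $x$, and hence in $F(S)\sK_2$ for a fixed finite set $\sK_2$.

Take $x_n\in S$ with $x_n\to\xi_0$. For any $y\in\Ga$ and $y'\in\Ga'$, we have $x_ny\to\xi_0$ and $F(x_n)y'\to f\xi_0$. Therefore $\Ga=S^{-1}S\sK_1^{-1}$ and $\Ga'=F(S)^{-1}F(S)\sK_2$.
\end{proof}

\begin{lemma}\label{lem.jordan}
For all $(x,x')\in\Sigma$, we have $\lambda'_{\theta'}(x')=L\lambda_\theta(x)$.
\end{lemma}

\begin{proof}
Compute both sides of $\nu'_\psi(f(xE))=\nu'_\psi(x'f(E))$, for $E\subset W$, using \eqref{eq.D}. The densities are continuous and $\M$ spans $\fa_\theta^*$, so
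$$\sigma'(x',f\xi)-\sigma(x,\xi)=D_z(\xi)-D_z(x\xi)\qquad(\xi\in W).$$
The right side is bounded. Applying Lemma \ref{lem.gp}(2) to three fixed points of $W$ and to their images, we see that $\mu'(x')-\mu(x)$ is bounded on $\Sigma$. Now replace $(x,x')$ by its powers.
\end{proof}

\subsection*{Proof of Theorem \ref{thm.main}}
Let $H$ be the Zariski closure of $\Sigma$ in $G\times G'$. It is a group, so it contains $\Delta$. By Lemma \ref{lem.index}, its Lie algebra $\mathfrak h$ projects onto both $\mathfrak g$ and $\mathfrak g'$. By Goursat's lemma, $\mathfrak h$ is the direct sum of an ideal of $\mathfrak g$, an ideal of $\mathfrak g'$, and the graph of an isomorphism between the complementary ideals. In particular, $H^\circ$ is semisimple. After a conjugation in $G\times G'$, which does not change Jordan projections, it has a Cartan subspace $\fa_H$ with a positive chamber contained in $\fa^+\times{\fa'}^+$.

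The semigroup $\Sigma\cap H^\circ$ is Zariski dense in $H^\circ$. By Lemma \ref{lem.jordan} and Theorem \ref{thm.benoist},
\begin{equation}\label{eq.graph}
p_{\theta'}(v')=Lp_\theta(v)\qquad\text{for all }(v,v')\in\fa_H .
\end{equation}
Since $\theta$ contains a root of every simple factor, $p_\theta$ does not vanish on the Cartan subspace of any simple factor. The same holds for $\theta'$. So \eqref{eq.graph} forces both ideals to be zero, and $\mathfrak h$ is the graph of an isomorphism $\mathfrak g\to\mathfrak g'$.

As $G$ and $G'$ are connected with trivial center, this isomorphism integrates to an isomorphism $\pi:G\to G'$, and the normalizer of $\mathfrak h$ in $G\times G'$ is the graph of $\pi$. Hence $\Delta$ is contained in this graph. By Lemma \ref{lem.index}, $\pi$ maps a finite index subgroup of $\Ga$ onto a finite index subgroup of $\Ga'$.\qed

\subsection*{Proof of Theorem \ref{thm.orbit}}
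Commensurable groups have orbits at finite Hausdorff distance, so (2) implies (1). Assume (1). By Proposition \ref{prop.riem}, there is an $L$-rough isometry with $L$ a linear isometry. Let $\pi$ be the isomorphism constructed above. By \eqref{eq.graph}, the map induced by $\pi$ on the positive Weyl chambers is $L$. So the $\pi$-equivariant diffeomorphism $\iota:X\to X'$ is an isometry, and $\iota\Ga\iota^{-1}=\pi(\Ga)$ is commensurable with $\Ga'$.\qed

\begin{thebibliography}{99}

\bibitem{Ben} Y. Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. 7 (1997).

\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem{Bow} B. Bowditch, \emph{Cut points and canonical splittings of hyperbolic groups}, Acta Math. 180 (1998).

\bibitem{Bur} M. Burger, \emph{Intersection, the Manhattan curve, and Patterson-Sullivan theory in rank 2}, Int. Math. Res. Not. (1993).

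\bibitem{CT} R. Canary and K. Tsouvalas, \emph{Topological restrictions on Anosov representations}, J. Topol. 13 (2020).

\bibitem{CZZcusp} R. Canary, T. Zhang and A. Zimmer, \emph{Cusped Hitchin representations and Anosov representations of geometrically finite Fuchsian groups}, Adv. Math. 404 (2022).

\bibitem{CZZtr} R. Canary, T. Zhang and A. Zimmer, \emph{Patterson-Sullivan measures for transverse subgroups}, J. Mod. Dyn. 20 (2024).

\bibitem{CZZrel} R. Canary, T. Zhang and A. Zimmer, \emph{Patterson-Sullivan measures for relatively Anosov groups}, arXiv:2308.04023.

\bibitem{Chi} E. M. Chirka, \emph{Complex analytic sets}, Kluwer, 1989.

\bibitem{CP} D. Cooper and T. Pignataro, \emph{On the shape of Cantor sets}, J. Differential Geom. 28 (1988).

\bibitem{DK} F. Dal'Bo and I. Kim, \emph{A criterion of conjugacy for Zariski dense subgroups}, C. R. Acad. Sci. Paris 330 (2000).

\bibitem{Dey} S. Dey, \emph{On Borel Anosov subgroups of $\operatorname{SL}(d,\R)$}, Geom. Topol. 29 (2025).

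\bibitem{Dru} C. Dru\c tu, \emph{Quasi-isometric classification of non-uniform lattices in semisimple groups of higher rank}, Geom. Funct. Anal. 10 (2000).

\bibitem{Esk} A. Eskin, \emph{Quasi-isometric rigidity of nonuniform lattices in higher rank symmetric spaces}, J. Amer. Math. Soc. 11 (1998).

\bibitem{FM} K. Falconer and D. Marsh, \emph{On the Lipschitz equivalence of Cantor sets}, Mathematika 39 (1992).

\bibitem{GM} D. Groves and J. Manning, \emph{Dehn filling in relatively hyperbolic groups}, Israel J. Math. 168 (2008).

\bibitem{KLS} A. Kar, J.-F. Lafont and B. Schmidt, \emph{Rigidity of almost-isometric universal covers}, Indiana Univ. Math. J. 65 (2016).

\bibitem{KO} D. M. Kim and H. Oh, \emph{Relatively Anosov groups: finiteness, measure of maximal entropy, and reparameterization}, arXiv:2404.09745.

\bibitem{KOconf} D. M. Kim and H. Oh, \emph{Conformal measure rigidity for representations via self-joinings}, Adv. Math. 458 (2024).

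\bibitem{KZ} D. M. Kim and A. Zimmer, \emph{Rigidity for Patterson-Sullivan systems with applications to random walks and entropy rigidity}, arXiv:2505.16556.

\bibitem{Lab} F. Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).

\bibitem{Sch} R. Schwartz, \emph{The quasi-isometry classification of rank one lattices}, Publ. Math. IH\'ES 82 (1995).

\bibitem{Swa} G. A. Swarup, \emph{On the cut point conjecture}, Electron. Res. Announc. Amer. Math. Soc. 2 (1996).

\bibitem{ZZ} F. Zhu and A. Zimmer, \emph{Relatively Anosov representations via flows I: theory}, arXiv:2207.14737.

\end{thebibliography}

\end{document}
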